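\documentclass{amsart}

\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title[Chern numbers of Calabi--Yau manifolds]{The second Chern class bounds all Chern numbers of a Calabi--Yau manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14J32, 14J60, 14C17}


\keywords{Calabi--Yau manifold, Chern number, Bogomolov inequality, Segre class, nef vector bundle}

\begin{abstract}
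Let $X$ be a complex projective manifold of dimension $n$ with numerically trivial canonical class, and let $H$ be an ample divisor. We show that all Chern numbers of $X$ are bounded by $H^{n-2}c_2(X)$ times a constant depending only on $n$. For a threefold and a very ample $H$ we obtain $-4Hc_2(X)\leq c_3(X)\leq 10Hc_2(X)$, with equality on the left only for quintics and \'etale quotients of abelian threefolds. The main tool is an extension of Bogomolov's inequality to the higher Segre classes of nef semistable bundles. As an application, a Calabi--Yau threefold in $\mathbb{P}^6$ has degree at most $33$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S1}

Let $X$ be a complex projective manifold of dimension $n$ with $K_X\equiv0$, and let $H$ be an ample divisor. Yau's theorem \cite{Yau} implies that $H^{n-2}c_2(X)\geq0$, and that equality holds exactly when $X$ is a finite \'etale quotient of an abelian variety (see \cite{Kob}). So the vanishing of this single number forces the vanishing of all Chern numbers. This raises the question whether the same number bounds them. For simply connected Calabi--Yau threefolds, the question is part of the problem of finding the relations among Wall's invariants: the cubic form, the linear form $c_2$ and the Euler number $c_3$ (see \cite{Wall, KW}).

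The earlier bounds known to us all involve the degree $H^n$. Chang and Lopez \cite{CL} bounded the Euler number of a Calabi--Yau threefold linearly in the degree. For very ample $H$, Kanazawa and Wilson \cite{KW} obtained
$$-36H^3-80\leq\tfrac12c_3(X)\leq6H^3+40.$$
Better bounds of this kind follow by applying the inequalities of Fulton--Lazarsfeld \cite{FL} and Khovanskii--Teissier to the first jet bundle of $H$ (see Remark \ref{compare}). They keep a term proportional to $H^3$, and so lose their force when $Hc_2(X)$ is small compared with $H^3$. In another direction, bounds for the third Chern class of stable objects were proposed in \cite{DRY, BMT}. Li, Liu, Perry and Zhao \cite{LLPZ} recently proved such an inequality on every smooth projective variety in characteristic zero. For the tangent bundle of a Calabi--Yau threefold, its correction term is a multiple of $\sqrt{H^3\cdot Hc_2(X)}$ with a coefficient depending on $(X,H)$.

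We answer the question in all dimensions. For the third Chern class the bound is explicit, and on one side it is optimal.

\begin{theorem}\label{main}
Let $X$ be a smooth complex projective variety of dimension $n\geq3$ with $K_X\equiv0$, and let $H$ be an ample divisor on $X$.
\begin{enumerate}
\item If $H$ is very ample, then
$$-\frac{2(n+3)}{3}H^{n-2}c_2(X)\leq H^{n-3}c_3(X)\leq\frac{2n(n+2)}{3}H^{n-2}c_2(X).$$
Equality holds on the left if and only if either $X$ is a finite \'etale quotient of an abelian variety, or $|H|$ embeds $X$ as a hypersurface of degree $n+2$ in $\mathbb{P}^{n+1}$.
\item There is a constant $C_n$, depending only on $n$, such that
$$\big|H^{n-k}c_{i_1}(X)\cdots c_{i_l}(X)\big|\leq C_n\,H^{n-2}c_2(X)$$
for all positive integers $i_1,\dots,i_l$ with $1\leq k=i_1+\cdots+i_l\leq n$.
\end{enumerate}
\end{theorem}

We do not claim that the upper bound in (1) is optimal, and we have not optimized $C_n$. The theorem gives no bound for $H^{n-2}c_2(X)$ itself or for individual Hodge numbers. In particular, it does not address the boundedness of Calabi--Yau manifolds.

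Part (1) is a case of a general inequality for Segre classes. Our conventions for slopes and Segre classes are fixed in Section \ref{S2}.

\begin{theorem}\label{Segre}
Let $X$ be a smooth complex projective variety of dimension $n\geq2$ with an ample divisor $H$. Let $E$ be a nef and $\mu_H$-semistable vector bundle of rank $r\geq2$ and slope $\mu>0$. Set
$$\sigma_k=\frac{H^{n-k}s_k(E)}{\binom{r+k-1}{k}\mu^k},\qquad 0\leq k\leq n.$$
Then
\begin{equation}\label{chain}
H^n=\sigma_0=\sigma_1\geq\sigma_2\geq\cdots\geq\sigma_n\geq0.
\end{equation}
Suppose moreover that $2\leq k<n$ and $\sigma_k>0$. Put $N=r+k-1$, $\rho=\sigma_k/\sigma_{k-1}$ and $w=\max\{0,\frac{N\rho-k}{(r-1)\rho}\}$. Then
\begin{equation}\label{refined}
\sigma_{k+1}\leq\frac{(k+1)N-(r-1)w^{N+1}}{k(N+1)}\,\rho\,\sigma_k,
\end{equation}
and $\sigma_{k+1}<\sigma_k$ unless $\rho=1$.
\end{theorem}

When $c_1(E)$ is proportional to $H$, the inequality $\sigma_1\geq\sigma_2$ is Bogomolov's inequality \cite{Bog}; its formulation by the second Segre class appears in \cite{Div}. With the term in $w$ deleted, \eqref{refined} is the Khovanskii--Teissier inequality on $\mathbb{P}(E)$, which does not use stability.

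Here is an outline of the proofs. Following Bogomolov, we count sections of twisted symmetric powers. Semistability bounds their order of vanishing along a fibre of a finite projection to $\mathbb{P}^k$. A monomial count then shows that the number of sections, divided by the number of sections of a line bundle of the same slope on $\mathbb{P}^k$, is nondecreasing in the twist. Integrating this monotonicity gives Theorem \ref{Segre}. For Theorem \ref{main} (2) we also need to bound the intermediate cohomology. We do so by restricting to hyperplane sections and comparing with the leading term of the Riemann--Roch formula. The same device is applied to pullbacks by isogenies in \cite{BMS} and to Frobenius pullbacks in \cite{Sun}.

\subsection*{Applications}

For threefolds, Theorem \ref{main} gives the following bounds on the Euler number.

\begin{corollary}\label{Euler}
Let $X$ be a smooth complex projective threefold with $K_X\equiv0$.
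\begin{enumerate}
\item For every ample divisor $H$ we have
$$-80Hc_2(X)\leq c_3(X)\leq200Hc_2(X).$$
\item If $X$ is simply connected and $H$ is very ample, then
$$h^{2,1}(X)-h^{1,1}(X)\leq24h^0(\mathcal{O}_X(H))-4H^3,$$
with equality only for quintics with their hyperplane class.
\end{enumerate}
\end{corollary}

The possible degrees of Calabi--Yau threefolds in $\mathbb{P}^6$ are not known. Tonoli \cite{Ton} constructed examples of degree up to $17$, and the upper bound recorded in \cite{KK} is $41$. The Khovanskii--Teissier inequality lowers it to $39$. We narrow the gap further, without closing it.

\begin{corollary}\label{degree}
Let $X\subset\mathbb{P}^{2n}$ be a smooth complex projective variety of dimension $n\geq2$ with $K_X\equiv0$. Then $\deg X\leq\binom{2n+1}{n}$. If $n=3$, then $\deg X\leq33$.
\end{corollary}

For $n=2$ the bound is attained by the abelian surfaces of Horrocks and Mumford \cite{HM}.

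\subsection*{Organization of the paper}
Section \ref{S2} collects the facts we use on stability, Segre classes and volumes. In Section \ref{S3} we prove the monotonicity statement (Lemma \ref{growth}) and deduce Theorem \ref{Segre}. Section \ref{S4} contains the proof of Theorem \ref{main}, and Section \ref{S5} the proofs of the corollaries.

\subsection*{Notation}
All varieties are defined over $\mathbb{C}$. We write $\equiv$ for numerical equivalence, $c_i(X)$ for $c_i(T_X)$, and $E(D)$ for $E\otimes\mathcal{O}_X(D)$. Pullbacks and restrictions of divisors and bundles keep their names when no confusion can arise. The dual of $E$ is $E^{\vee}$. We denote by $\mathbb{P}(E)$ the bundle of one-dimensional quotients of $E$, and by $\xi$ the class of $\mathcal{O}_{\mathbb{P}(E)}(1)$. For $a\in\mathbb{Q}$, we say that $E\langle aH\rangle$ is nef (resp. ample) if $\xi+aH$ is so.

\section{Preliminaries}\label{S2}

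In this section $X$ is a smooth projective variety of dimension $n\geq2$, and $H$ is an ample divisor on $X$.

\subsection{Stability and restriction}
The slope of a nonzero torsion free sheaf $E$ is normalized as
$$\mu_H(E)=\frac{H^{n-1}c_1(E)}{H^n\rank E},$$
so that $\mu_H(E(jH))=\mu_H(E)+j$. The sheaf $E$ is $\mu_H$-semistable if none of its nonzero subsheaves has larger slope. An extension of semistable bundles of the same slope is semistable. In characteristic zero, so are duals, tensor products, symmetric powers and exterior powers of semistable bundles \cite[Chapter 3]{HL}.

\begin{definition}
Suppose that $H$ is very ample. An \emph{$H$-flag} is a chain
$$Y_1\subset Y_2\subset\cdots\subset Y_n=X$$
of smooth connected subvarieties such that $Y_{k-1}$ is a member of $|\mathcal{O}_{Y_k}(H)|$ for $2\leq k\leq n$. It is \emph{adapted} to a vector bundle $E$ if $E|_{Y_1}$ is semistable.
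\end{definition}

Flenner's restriction theorem and Bertini's theorem give the following.

\begin{theorem}[{\cite[Theorem 7.1.1]{HL}}]\label{Flenner}
If $E$ is a $\mu_H$-semistable vector bundle, then for some positive integer $b$ there is a $bH$-flag adapted to $E$.
\end{theorem}

The integer $b$ depends on $X$ and $E$. This will not matter, because we only apply the theorem to inequalities that are invariant under rescaling $H$.

If $K_X\equiv0$, then the class of $H$ contains a Ricci-flat K\"ahler metric \cite{Yau}. Hence $\Omega^1_X$ is $\mu_H$-semistable of slope $0$ (see \cite{Kob}).

\subsection{Segre classes}
Let $E$ be a vector bundle of rank $r$. Its Segre class $s_k(E)$ is the pushforward of $\xi^{r+k-1}$ from $\mathbb{P}(E)$. Equivalently,
\begin{equation}\label{gen}
\sum_{k\geq0}s_k(E)=c(E^{\vee})^{-1}=\exp\Big(\sum_{k\geq1}(k-1)!\ch_k(E)\Big).
\end{equation}
For a divisor $D$ one has
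\begin{equation}\label{twist}
s_k(E(D))=\sum_{j=0}^k\binom{r+k-1}{k-j}s_j(E)D^{k-j}.
\end{equation}
If $c_1(E)\equiv0$, then $s_2(E)\equiv-c_2(E)$ and $s_3(E)\equiv c_3(E)$.

\subsection{Volumes and vanishing}\label{S2.3}
The volume of a divisor $D$ on a projective variety $P$ of dimension $N$ is
$$\vol(D)=\limsup_{m\to\infty}\frac{h^0(P,\mathcal{O}_P(mD))}{m^N/N!}.$$
It extends to a continuous function on real numerical classes, homogeneous of degree $N$. This function is positive exactly on the big cone, and equals $D^N$ for nef $D$ \cite[Section 2.2]{Laz}. Moreover $\vol^{1/N}$ is concave on the big cone \cite[Theorem 11.4.9]{Laz}.

We also use Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz}. For an ample divisor $A$ and a coherent sheaf $\mathcal{F}$ on $P$, it provides an $m_0$ such that $H^i(P,\mathcal{F}(mA+D))=0$ for all $i>0$, all $m\geq m_0$ and all nef divisors $D$.

\section{Segre classes of nef semistable bundles}\label{S3}

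This section is devoted to Theorem \ref{Segre}. The upper bound in the next lemma is an estimate of Le Potier--Simpson type (compare \cite[Section 3.3]{HL}). The monotonicity is a weak form of Macaulay's growth theorem \cite{Mac}, applied to initial terms of sections.

\begin{lemma}\label{growth}
Let $(Y_k)$ be an $H$-flag on $X$, let $1\leq k\leq n$, and let $G$ be a vector bundle on $Y_k$ with $H^0(Y_1,G(-H))=0$. Then $H^0(Y_k,G(jH))=0$ for $j<0$. For $j\geq0$ the quotient
$$h^0(Y_k,G(jH))\Big/\binom{j+k}{k}$$
is nondecreasing in $j$ and is at most $H^n\rank G$.
\end{lemma}

\begin{proof}
We may choose the flags in Theorem \ref{Flenner} to be cut out by divisors on $X$, and we use only such flags throughout the paper. Thus $Y_1\subset Y_k$ is defined by $k-1$ sections of $\mathcal{O}_{Y_k}(H)$. Add two sections without common zeros on $Y_1$. These $k+1$ sections define a finite flat morphism $f:Y_k\to\mathbb{P}^k$ of degree $H^n$, and $Y_1=f^{-1}(\ell)$ for a line $\ell$. The vector bundle $\mathcal{G}=f_*G$ has rank $R=H^n\rank G$ and satisfies
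$$H^0(\mathcal{G}(j))=H^0(Y_k,G(jH)),\qquad H^0(\mathcal{G}(-1)|_{\ell})=0.$$

Choose homogeneous coordinates $x_0,\dots,x_k$ such that $y=[1:0:\cdots:0]$ lies on $\ell$. By semicontinuity, $H^0(\mathcal{G}(-1)|_{\ell'})=0$ for a general line $\ell'$ through $y$. If a section of $\mathcal{G}(j)$ vanishes to order greater than $j$ at $y$, then it vanishes on all these lines, and so it is zero. In particular $H^0(\mathcal{G}(j))=0$ for $j<0$.

Now let $j\geq0$. Near $y$ we use the coordinates $z_l=x_l/x_0$, a frame $e_1,\dots,e_R$ of $\mathcal{G}$, and the trivialization $x_0^j$ of $\mathcal{O}(j)$. Order the terms $z^{\alpha}e_i$ first by $|\alpha|$, then lexicographically by $\alpha$, and then by $i$. For a nonzero section $s$ of $\mathcal{G}(j)$, let $\ini(s)$ be the least term occurring in its Taylor expansion at $y$. Let $A_j$ be the set of these initial terms. Then $\#A_j=h^0(\mathcal{G}(j))$, and every $z^{\alpha}e_i\in A_j$ has $|\alpha|\leq j$.

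Setting $a_0=j-|\alpha|$ and $a_l=\alpha_l$ for $l\geq1$, we regard $A_j$ as a set of pairs $(a,i)$ with $a\in\mathbb{Z}_{\geq0}^{k+1}$ and $|a|=j$. This shows that $\#A_j\leq R\binom{j+k}{k}$.

We have $\ini(x_0s)=\ini(s)$, and $\ini(x_ls)=z_l\ini(s)$ for $l\geq1$. Hence $(a,i)\in A_j$ implies $(a+\epsilon_l,i)\in A_{j+1}$ for each unit vector $\epsilon_l$, $0\leq l\leq k$. Therefore
$$(j+k+1)\#A_j=\sum_{l=0}^k\sum_{(a,i)\in A_j}(a_l+1)\leq\sum_{l=0}^k\sum_{(b,i)\in A_{j+1}}b_l=(j+1)\#A_{j+1}.$$
This is the asserted monotonicity.
\end{proof}

For the rest of this section, $X$, $H$ and $E$ are as in Theorem \ref{Segre}. Replacing $H$ by $bH$ divides $\mu$ by $b$, and so multiplies every $\sigma_k$ by $b^n$. By Theorem \ref{Flenner} we may therefore assume that there is an $H$-flag $(Y_k)$ adapted to $E$. For $1\leq k\leq n$ and real $u\geq0$ define
$$g_k(u)=\frac{\vol\big(\xi+(u-1)\mu H\big)}{\binom{r+k-1}{k}\mu^k},$$
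where the volume is taken on $\mathbb{P}(E|_{Y_k})$. The function $g_k$ is continuous. Since $E$ is nef, we have $g_k(1)=\sigma_k\geq0$.

\begin{proposition}\label{volume}
The functions $g_k$ have the following properties.
\begin{enumerate}
\item The quotient $g_k(u)/u^k$ is nondecreasing for $u>0$.
\item If $k<n$, then $\sigma_{k+1}\leq(k+1)\int_0^1g_k(u)\,du$.
\item If $\sigma_k>0$ and $N=r+k-1$, then for $0\leq u\leq1$ we have
$$g_k(u)\leq\sigma_k\max\{0,\lambda(u)\}^N,\quad\text{where }\lambda(u)=1+\frac{k\sigma_{k-1}}{N\sigma_k}(u-1).$$
\end{enumerate}
\end{proposition}

\begin{proof}
For positive integers $m$ with $m\mu\in\mathbb{Z}$, put $G_m=(\Sym^mE)(-m\mu H)$. Its restriction to $Y_1$ is semistable of degree $0$, so Lemma \ref{growth} applies to $G_m$ on every $Y_k$. For rational $u\geq0$ we have
\begin{equation}\label{limit}
\limsup_{m}\frac{h^0(Y_k,G_m(um\mu H))}{m^{r+k-1}}=\frac{\mu^kg_k(u)}{k!\,(r-1)!}.
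\end{equation}
Here $m$ runs through the multiples of any fixed positive integer clearing the denominators of $\mu$ and $u\mu$.

(1) Let $0<u<u'$ be rational. Compare the quotients in Lemma \ref{growth} at $j=um\mu$ and $j=u'm\mu$. Then \eqref{limit} gives $g_k(u)/u^k\leq g_k(u')/u'^k$. The real case follows by continuity.

(2) By Lemma \ref{growth} we have $H^0(Y_{k+1},G_m(-H))=0$. The restriction sequences for $Y_k\subset Y_{k+1}$ then give
$$h^0(Y_{k+1},\Sym^mE)\leq\sum_{j=0}^{m\mu}h^0(Y_k,G_m(jH)).$$
The summands are nondecreasing in $j$. Fix a positive integer $l$, and take $m$ such that $l$ divides $m\mu$. The sum is then at most
$$\Big(\frac{m\mu}{l}+1\Big)\sum_{i=1}^lh^0\Big(Y_k,G_m\Big(\frac{im\mu}{l}H\Big)\Big).$$
Dividing by $m^{r+k}$ and using \eqref{limit} on both sides, we get
$$\sigma_{k+1}\leq\frac{k+1}{l}\sum_{i=1}^lg_k(i/l).$$
Now let $l\to\infty$.

(3) For $u\geq1$ the class $\xi+(u-1)\mu H$ is nef, so its volume is its top self-intersection. The right derivative of $g_k$ at $1$ is therefore
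$$\frac{N\mu\,H^{n-k+1}s_{k-1}(E)}{\binom{N}{k}\mu^k}=k\sigma_{k-1}.$$
The set where $g_k>0$ is an interval containing $1$ in its interior, and $(g_k/\sigma_k)^{1/N}$ is concave on it. This function has the same value and right derivative at $1$ as $\lambda$, so it is at most $\lambda$ on that interval. Outside the interval $g_k$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Segre}]
The equalities $H^n=\sigma_0=\sigma_1$ follow from the definitions. For $1\leq k<n$, parts (1) and (2) of Proposition \ref{volume} give
\begin{equation}\label{step}
\sigma_{k+1}\leq(k+1)\int_0^1g_k(u)\,du\leq(k+1)\int_0^1\sigma_ku^k\,du=\sigma_k.
\end{equation}
This proves \eqref{chain}.

Suppose that $2\leq k<n$ and $\sigma_k>0$. Then $0<\rho\leq1$ and $\lambda(u)=1+k(u-1)/(N\rho)$. The derivative of $\lambda^N$ at $1$ is $k/\rho$. If $\rho<1$, it follows that $\lambda(u)^N<u^k$ for $u$ slightly less than $1$. The second inequality in \eqref{step} is then strict.

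It remains to prove \eqref{refined}. Put $u_0=(N\rho-k)/(r-1)$, so that $u_0\leq1$. If $u_0>0$, then $\lambda(u_0)=u_0/\rho=w$. On $[u_0,1]$ we use Proposition \ref{volume} (3). On $[0,u_0]$, parts (1) and (3) give $g_k(u)\leq\sigma_kw^N(u/u_0)^k$. Hence
$$\int_0^1g_k(u)\,du\leq\sigma_k\Big(\frac{\rho w^{N+1}}{k+1}+\frac{N\rho\,(1-w^{N+1})}{k(N+1)}\Big).$$
If $u_0\leq0$, then $w=0$ and $\lambda(0)\leq0$, and the same bound follows from part (3) alone. Multiplying by $k+1$ and using $N-k=r-1$, we obtain \eqref{refined}.
\end{proof}

\begin{corollary}\label{c3}
Let $X$ be a smooth projective variety of dimension $n\geq3$ with an ample divisor $H$. Let $F$ be a $\mu_H$-semistable bundle of rank $r\geq2$ with $c_1(F)\equiv0$. If $F(aH)$ is nef for a positive integer $a$, then
$$H^{n-3}c_3(F)\leq\tfrac23(r+2)a\,H^{n-2}c_2(F).$$
If equality holds, then $H^{n-2}c_2(F)=0$ or $H^{n-2}s_2(F(aH))=0$.
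\end{corollary}

\begin{proof}
Apply Theorem \ref{Segre} to $E=F(aH)$, which has slope $a$. By \eqref{twist},
\begin{equation}\label{s23}
\begin{aligned}
\sigma_2&=H^n-\frac{H^{n-2}c_2(F)}{\binom{r+1}{2}a^2},\\
\sigma_3&=H^n+\frac{H^{n-3}c_3(F)-(r+2)aH^{n-2}c_2(F)}{\binom{r+2}{3}a^3}.
\end{aligned}
\end{equation}
Since $\binom{r+2}{3}=\frac{r+2}{3}\binom{r+1}{2}$, the asserted inequality is equivalent to $\sigma_3\leq\sigma_2$. Equality forces $\sigma_2=\sigma_1$ or $\sigma_2=0$.
\end{proof}

\section{The proof of the main theorem}\label{S4}

\subsection{The third Chern class}\label{S4.1}
Let $X$ be a smooth projective variety of dimension $n\geq2$ with $K_X\equiv0$. Embed $X$ in a projective space $\mathbb{P}(V)$, with hyperplane class $H$ and normal bundle $\mathcal{N}$. The bundle $J$ of first order jets of $\mathcal{O}_X(H)$ fits into two exact sequences
\begin{gather}
0\to\Omega^1_X(H)\to J\to\mathcal{O}_X(H)\to0,\label{jet1}\\
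0\to\mathcal{N}^{\vee}(H)\to V\otimes\mathcal{O}_X\to J\to0.\label{jet2}
\end{gather}
By \eqref{jet1}, $J$ is $\mu_H$-semistable of rank $n+1$ and slope $1$. By \eqref{jet2}, it is globally generated, hence nef.

\begin{proof}[Proof of Theorem \ref{main} (1)]
Take $V=H^0(\mathcal{O}_X(H))$. The bundle $F=J(-H)$ has $c_i(F)=(-1)^ic_i(X)$. Corollary \ref{c3}, with $r=n+1$ and $a=1$, gives the lower bound.

Next take $F=\Omega^{n-1}_X\cong T_X(K_X)$, so that $c_i(F)\equiv c_i(X)$. The bundle $F(nH)$ is a quotient of the restriction of the globally generated bundle $\Omega^{n-1}_{\mathbb{P}(V)}(n)$. Corollary \ref{c3}, with $r=a=n$, gives the upper bound.

Suppose that the lower bound is attained. If $H^{n-2}c_2(X)=0$, then $X$ is a finite \'etale quotient of an abelian variety. Otherwise $H^{n-2}s_2(J)=0$. Let $Q=\mathcal{N}(-H)$, and let $q\geq1$ be its rank. By \eqref{jet2} and \eqref{gen}, $Q$ is globally generated and
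\begin{equation}\label{normal}
c_k(Q)=s_k(J)\quad\text{for all }k.
\end{equation}
In particular $\det Q\equiv(n+1)H$ is ample and $H^{n-2}c_2(Q)=0$.

Assume that $q\geq2$. The degeneracy locus of $q-1$ general sections of $Q$ is empty or of pure codimension two, and it represents $c_2(Q)$. It must therefore be empty, and we get an exact sequence
$$0\to\mathcal{O}_X^{\oplus(q-1)}\to Q\to\det Q\to0.$$
This sequence splits by Kodaira's vanishing theorem, so $H^0(Q^{\vee})\neq0$. But $H^0(Q^{\vee})$ is the kernel of $V\to H^0(J)$. That map is injective, because its composition with $H^0(J)\to H^0(\mathcal{O}_X(H))$ is the identity. This contradiction shows that $q=1$. Thus $X$ is a hypersurface, and its degree is $n+2$ by adjunction.

Conversely, for such a hypersurface \eqref{normal} gives $s_2(J)=s_3(J)=0$, so $\sigma_2=\sigma_3$. For an \'etale quotient of an abelian variety both sides of the inequality vanish.
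\end{proof}

\begin{remark}\label{compare}
Let $n=3$, $d=H^3$ and $c=Hc_2(X)$. Then
$$H^2s_1(J)=4d,\qquad Hs_2(J)=10d-c,\qquad s_3(J)=20d-6c-c_3(X).$$
The standard Khovanskii--Teissier inequality for these three numbers reads
\begin{equation}\label{KT}
c_3(X)\geq-5d-c-\frac{c^2}{4d}.
\end{equation}
It implies $c_3(X)\geq-4c$ when $c\geq2d$, so the new range of that bound is $c<2d$. Inequality \eqref{refined} improves \eqref{KT} in the larger range $c<6d$, where it gives
$$c_3(X)\geq-5d-c-\frac{c^2}{4d}+\frac{3125}{2916}\cdot\frac{(6d-c)^6}{d\,(10d-c)^4}.$$
\end{remark}

\subsection{Arbitrary Chern numbers}
Theorem \ref{Segre} bounds each Segre class from one side. The next proposition gives two-sided bounds.

\begin{proposition}\label{twosided}
Let $X$ be a smooth projective variety of dimension $n\geq2$ with an ample divisor $H$. Let $F$ be a $\mu_H$-semistable bundle of rank $r$ with $c_1(F)\equiv0$. Suppose that $F\langle aH\rangle$ and $F^{\vee}\langle aH\rangle$ are ample for a rational number $a>0$. Then for $2\leq k\leq n$ we have
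$$\big|H^{n-k}s_k(F)\big|\leq(k-1)(2a)^{k-2}\,\frac{(r+k-1)!}{(r+1)!}\,H^{n-2}c_2(F).$$
\end{proposition}

\begin{proof}
The statement is unchanged when $(H,a)$ is replaced by $(bH,a/b)$. So we may assume that there is an $H$-flag $(Y_k)$ adapted to $F$. Put $F_m=\Sym^mF$ and $R_m=\rank F_m=O(m^{r-1})$, where $m$ is large and $am\in\mathbb{Z}$. The implied constants below may depend on $X$, $H$, $F$, $a$ and the flag, but not on $m$ or on the twist $j$. The Riemann--Roch theorem on $\mathbb{P}(F|_{Y_k})$ gives
\begin{equation}\label{RR}
\chi(Y_k,F_m)=\frac{H^{n-k}s_k(F)}{(r+k-1)!}\,m^{r+k-1}+O(m^{r+k-2}).
\end{equation}

\medskip
\noindent{\bf Step 1.} {\em The extreme degrees and the extreme twists.}
\medskip

Fix an integer $t\geq0$ such that $tH-K_{Y_k}$ is linearly equivalent to an effective divisor on $Y_k$ for every $k$. By Serre duality,
$$h^k(Y_k,F_m(jH))\leq h^0(Y_k,F_m^{\vee}((t-j)H)).$$
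Lemma \ref{growth} applies to both $F_m$ and $F_m^{\vee}$. It yields
\begin{equation}\label{ends}
h^0(Y_k,F_m)+h^k(Y_k,F_m)=O(m^{r-1}),
\end{equation}
and, for $|j|\leq am$,
\begin{equation}\label{ends2}
h^0(Y_2,F_m(jH))+h^2(Y_2,F_m(jH))\leq\tfrac12R_mH^nj^2+O(m^r).
\end{equation}
For large $m$ we also have
\begin{equation}\label{van}
H^i(Y_k,F_m(jH))=0\quad\text{for }0<i<k\text{ and }|j|\geq am.
\end{equation}
For $j\geq am$ this is Fujita's vanishing theorem on $\mathbb{P}(F|_{Y_k})$, applied to the divisor $m(\xi+aH)+(j-am)H$. For $j\leq-am$, use Serre duality and $F_m^{\vee}\cong\Sym^m(F^{\vee})$, and apply the same theorem on $\mathbb{P}(F^{\vee}|_{Y_k})$ to the pullback of $\omega_{Y_k}$.

For $2\leq k\leq n$ we may therefore define
$$b_k(m)=\max\{h^i(Y_k,F_m(jH)):0<i<k,\ j\in\mathbb{Z}\}.$$

\medskip
\noindent{\bf Step 2.} {\em The bound on the surface.}
\medskip

Since $c_1(F_m)\equiv0$, for $|j|\leq am$ the Riemann--Roch theorem gives
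$$\chi(Y_2,F_m(jH))=\chi(Y_2,F_m)+\tfrac12R_mH^nj^2+O(m^r).$$
When we subtract this from \eqref{ends2}, the terms in $H^nj^2$ cancel. By \eqref{RR}, \eqref{van} and $s_2(F)\equiv-c_2(F)$, we are left with
\begin{equation}\label{b2}
b_2(m)\leq\frac{H^{n-2}c_2(F)}{(r+1)!}\,m^{r+1}+O(m^r).
\end{equation}

\medskip
\noindent{\bf Step 3.} {\em Induction on the dimension.}
\medskip

Let $k\geq3$. For $0<i<k-1$, the restriction sequence for $Y_{k-1}\subset Y_k$ gives
\begin{align*}
h^i(Y_k,F_m(jH))&\leq h^i(Y_k,F_m((j-1)H))+b_{k-1}(m),\\
h^{i+1}(Y_k,F_m((j-1)H))&\leq h^{i+1}(Y_k,F_m(jH))+b_{k-1}(m).
\end{align*}
Iterate the first inequality upwards from $j=-am$. Iterate the second, with $i=k-2$, downwards from $j=am$. In view of \eqref{van}, we obtain $b_k(m)\leq2am\,b_{k-1}(m)$. Together with \eqref{ends}, this shows that for all $2\leq k\leq n$,
$$|\chi(Y_k,F_m)|\leq(k-1)(2am)^{k-2}b_2(m)+O(m^{r-1}).$$
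Insert \eqref{RR} and \eqref{b2}, divide by $m^{r+k-1}$, and let $m\to\infty$.
\end{proof}

Call a bundle on $X$ \emph{standard} if it has the form $(\Omega_X^{p_1}\otimes\cdots\otimes\Omega_X^{p_e})^{\oplus j}$, with $1\leq p_i\leq n$ and $e,j\geq1$. The tuple $(p_1,\dots,p_e;j)$ is its \emph{type}.

\begin{lemma}\label{span}
Every monomial of degree $k\geq1$ in the Chern classes of $X$ is a rational linear combination of classes $s_k(F)$ with $F$ standard. The types and the coefficients depend only on $n$ and on the monomial.
\end{lemma}

\begin{proof}
By \eqref{gen}, $s_k(F^{\oplus j})$ is a polynomial in $j$ of degree at most $k$, whose linear coefficient is $(k-1)!\ch_k(F)$. By interpolation at $j=1,\dots,k+1$, it suffices to prove the lemma with $\ch_k(F)$ in place of $s_k(F)$.

Let $x_1,\dots,x_n$ be the Chern roots of $\Omega^1_X$, and let $t_1,\dots,t_l$ be positive integers. The product
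$$\prod_{i=1}^l\big(e^{t_ix_1}+\cdots+e^{t_ix_n}\big)$$
is a symmetric polynomial without constant term in $e^{x_1},\dots,e^{x_n}$. The elementary symmetric polynomials in these variables are the classes $\ch(\Omega_X^p)$. So the product is a universal linear combination of Chern characters of standard bundles.

Its part of degree $k$ is a polynomial in $t_1,\dots,t_l$. For $k_1+\cdots+k_l=k$, the coefficient of $t_1^{k_1}\cdots t_l^{k_l}$ is $\prod_i\ch_{k_i}(\Omega_X^1)$. Interpolating on $\{1,\dots,k+1\}^l$, we write each such product as a universal combination of classes $\ch_k(F)$ with $F$ standard. By Newton's identities, these products span the Chern monomials of degree $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2)]
By the theorem of Angehrn and Siu \cite{AS}, the ample divisor $A=K_X+(\binom{n+1}{2}+1)H$ is base point free. Hence $K_X+(n+2)A$ is very ample \cite[Example 1.8.23]{Laz}. It is numerically equivalent to a multiple of $H$ depending only on $n$. After changing $C_n$, we may thus assume that $H$ is very ample.

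The case $k=1$ is trivial, so let $k\geq2$. By Lemma \ref{span}, it is enough to bound $|H^{n-k}s_k(F)|$ for a standard bundle $F$ of a fixed type $(p_1,\dots,p_e;j)$. Such a bundle is $\mu_H$-semistable and has $c_1(F)\equiv0$. Its rank depends only on $n$ and the type, and so does the number $\gamma$ in the universal relation $c_2(F)\equiv\gamma c_2(X)$.

Put $p=p_1+\cdots+p_e$. Then $F$ is a direct summand of $((\Omega_X^1)^{\otimes p})^{\oplus j}$. The bundle $\Omega_X^1(2H)$ is globally generated, and we saw in Section \ref{S4.1} that $T_X(nH)$ is nef. Tensor products and quotients of nef bundles are nef \cite[Section 6.2]{Laz}. So $F\langle aH\rangle$ and $F^{\vee}\langle aH\rangle$ are ample for $a=np+1$. Proposition \ref{twosided} now gives the required bound.
\end{proof}

\begin{remark}
For $n\geq4$, the number $H^{n-2}c_2(X)$ in Theorem \ref{main} (2) cannot be replaced by a smaller power of it. Take the product of a quintic $(X_0,H_0)$ and a polarized abelian variety $(B,\Theta)$ of dimension $n-3$, with $H=H_0+m\Theta$. Then $|H^{n-3}c_3(X)|$ and $H^{n-2}c_2(X)$ are both fixed positive multiples of $m^{n-3}$.
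\end{remark}

\section{The proofs of Corollaries \ref{Euler} and \ref{degree}}\label{S5}

Let $X$ be a threefold with $K_X\equiv0$, and let $H$ be ample. The Riemann--Roch theorem and Kodaira's vanishing theorem give
\begin{equation}\label{h0}
Hc_2(X)=12h^0(\mathcal{O}_X(H))-2H^3.
\end{equation}

\begin{proof}[Proof of Corollary \ref{Euler}]
(1) By the theorem of Ein and Lazarsfeld \cite{EL}, $A=K_X+4H$ is base point free. So $K_X+5A\equiv20H$ is very ample, and we apply Theorem \ref{main} (1) to this divisor.

(2) Here $c_3(X)=2(h^{1,1}(X)-h^{2,1}(X))$. The inequality is then the lower bound of Theorem \ref{main} (1) combined with \eqref{h0}. A simply connected variety is not an \'etale quotient of an abelian variety, so equality occurs only for quintics.
\end{proof}

\begin{proof}[Proof of Corollary \ref{degree}]
Let $d=\deg X$, and keep the notation of Section \ref{S4.1} for the embedding $X\subset\mathbb{P}^{2n}$. The normal bundle $\mathcal{N}$ has rank $n$, and \eqref{jet2} gives $c_k(\mathcal{N}(-H))=s_k(J)$. By the self-intersection formula and \eqref{chain},
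$$d^2=c_n(\mathcal{N})=\sum_{k=0}^nH^{n-k}s_k(J)\leq d\sum_{k=0}^n\binom{n+k}{k}=d\binom{2n+1}{n}.$$
This proves the first assertion.

Now let $n=3$. If $X$ lies in a hyperplane $\mathbb{P}^5$, the self-intersection formula in $\mathbb{P}^5$ gives $d^2=15d-Hc_2(X)$, and so $d\leq15$. Otherwise $h^0(\mathcal{O}_X(H))\geq7$, and \eqref{h0} gives $Hc_2(X)\geq84-2d$. From $c(\mathcal{N})=(1+H)^7c(T_X)^{-1}$ and Theorem \ref{main} (1) we get
$$d^2=35d-7Hc_2(X)-c_3(X)\leq35d-3Hc_2(X)\leq41d-252.$$
The polynomial $d^2-41d+252$ is positive for $d\geq34$. Hence $d\leq33$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} U. Angehrn and Y.-T. Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. \textbf{122} (1995), 291--308.

\bibitem{BMS} A. Bayer, E. Macr\`i and P. Stellari, \emph{The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds}, Invent. Math. \textbf{206} (2016), 869--933.

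\bibitem{BMT} A. Bayer, E. Macr\`i and Y. Toda, \emph{Bridgeland stability conditions on threefolds I: Bogomolov--Gieseker type inequalities}, J. Algebraic Geom. \textbf{23} (2014), 117--163.

\bibitem{Bog} F. A. Bogomolov, \emph{Holomorphic tensors and vector bundles on projective varieties}, Math. USSR Izv. \textbf{13} (1979), 499--555.

\bibitem{CL} M.-C. Chang and A. F. Lopez, \emph{A linear bound on the Euler number of threefolds of Calabi--Yau and of general type}, Manuscripta Math. \textbf{105} (2001), 47--67.

\bibitem{Div} S. Diverio, \emph{Segre forms and Kobayashi--L\"ubke inequality}, Math. Z. \textbf{283} (2016), 1033--1047.

\bibitem{DRY} M. R. Douglas, R. Reinbacher and S.-T. Yau, \emph{Branes, bundles and attractors: Bogomolov and beyond}, arXiv:math/0604597.

\bibitem{EL} L. Ein and R. Lazarsfeld, \emph{Global generation of pluricanonical and adjoint linear series on smooth projective threefolds}, J. Amer. Math. Soc. \textbf{6} (1993), 875--903.

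\bibitem{FL} W. Fulton and R. Lazarsfeld, \emph{Positive polynomials for ample vector bundles}, Ann. of Math. (2) \textbf{118} (1983), 35--60.

\bibitem{HM} G. Horrocks and D. Mumford, \emph{A rank 2 vector bundle on $\mathbb{P}^4$ with 15,000 symmetries}, Topology \textbf{12} (1973), 63--81.

\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{KW} A. Kanazawa and P. M. H. Wilson, \emph{Trilinear forms and Chern classes of Calabi--Yau threefolds}, Osaka J. Math. \textbf{51} (2014), 203--213.

\bibitem{KK} G. Kapustka and M. Kapustka, \emph{Calabi--Yau threefolds in $\mathbb{P}^6$}, Ann. Mat. Pura Appl. (4) \textbf{195} (2016), 529--556.

\bibitem{Kob} S. Kobayashi, \emph{Differential geometry of complex vector bundles}, Princeton University Press, 1987.

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

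\bibitem{LLPZ} C. Li, Z. Liu, A. Perry and X. Zhao, \emph{Generalized Bogomolov--Gieseker inequalities via Frobenius}, arXiv:2610.18595.

\bibitem{Mac} F. S. Macaulay, \emph{Some properties of enumeration in the theory of modular systems}, Proc. London Math. Soc. (2) \textbf{26} (1927), 531--555.

\bibitem{Sun} H. M. Sun, \emph{Stability conditions on threefolds with vanishing Chern classes}, arXiv preprint, 2020.

\bibitem{Ton} F. Tonoli, \emph{Construction of Calabi--Yau 3-folds in $\mathbb{P}^6$}, J. Algebraic Geom. \textbf{13} (2004), 209--232.

\bibitem{Wall} C. T. C. Wall, \emph{Classification problems in differential topology V. On certain 6-manifolds}, Invent. Math. \textbf{1} (1966), 355--374.

\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

\end{thebibliography}

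\end{document}
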